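\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\title{On beaded Jacobi diagrams and the diffeomorphism groups of doubled handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Rib}{\mathrm{Rib}}
\newcommand{\inp}{\mathrm{in}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Surf}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
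\newcommand{\Ch}{\check{C}}
\newcommand{\hq}{/\!\!/}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $U_g$ be the double of a handlebody of genus $g$, that is, the connected sum of $g$ copies of $S^1\times S^2$. For every $g\geq 2$, we compute the rational cohomology ring of the classifying space of the identity component of its diffeomorphism group. It is the tensor product of an exterior algebra on $g$ classes of degree $3$ and of the Rees algebra of a filtration on the functions on marked surfaces. Circle actions detect all the non-nilpotent classes. The Rees algebra is free over a Pontryagin class, and its generators of highest degree are the weight systems on Jacobi diagrams with universal beads in the free group of rank $g$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{V}, Vespa uses beaded Jacobi diagrams to study the composition in Habiro and Massuyeau's category of Jacobi diagrams in handlebodies \cite{HM}. On a connected diagram $D$, beads in a group $G$ record a homomorphism $\pi_1(D)\to G$. In loop degree $g$ there is therefore a universal case, in which $D$ has no legs and the beads identify $\pi_1(D)$ with the free group $F_g$. We call such diagrams \textit{marked}, and we denote by $\J_g$ the space they span modulo the AS and IHX relations. The space of closed connected $G$-beaded diagrams of loop degree $g$ is
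$$\big(\J_g\otimes \Q[\mathrm{Hom}(F_g,G)/G]\big)_{\Out(F_g)},$$
and legs lead to other coefficient modules (see \cite{TW} for diagrams without beads).

The basic operation on these diagrams is Bar-Natan's thickening \cite{BN}, which turns a diagram into a signed sum of surfaces and underlies the $\mathfrak{gl}_N$ weight systems. In this paper we find the topological object in which $\J_g$ and the thickening live, and we compute its cohomology. This object is the classifying space $B\Diff_0(U_g)$, where $U_g=\#_g\, S^1\times S^2$ is the double of the handlebody of genus $g$ and $\Diff_0$ denotes the identity component of the diffeomorphism group.

The homotopy type of $\Diff(U_1)$ was determined by Hatcher \cite{H81}. For $g\geq 2$, the group of components is a finite extension of $\Out(F_g)$, by Laudenbach \cite{L}, but the identity component is much less understood. The diffeomorphism groups of connected sums were related to spaces of configurations in \cite{CR,HL}, and Kalliongis and McCullough showed that $\pi_1\Diff_0(U_g)$ is not finitely generated \cite{KM}. More recently, Boyd, Bregman and Steinebrunner constructed a contractible space of sphere systems \cite{BBS}, and computed the rational cohomology of $B\Diff^+(U_2)$ \cite{BBS2}. To our knowledge, the cohomology of $B\Diff_0(U_g)$ has not been determined before for general $g$.

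Let $\Surf_g$ be the set of compact oriented surfaces $S$ with boundary, marked by an outer isomorphism $F_g\simeq\pi_1(S)$. Each of them gives a circle action on $U_g\simeq\partial(S\times D^2)$, by rotation of the disc. A marked trivalent graph has $2g-2$ vertices, and its thickenings give a map from the cube $\{\pm1\}^{2g-2}$ to $\Surf_g$. Let $\V_k$ be the space of functions $\varphi:\Surf_g\to\Q$ which are polynomial of degree at most $k$ on each of these cubes. For $u$ a variable of degree $2$, we consider the graded algebra
\begin{equation}\label{Rees}
\R_g=\bigoplus_{k\geq0}\big\{\varphi\, u^k \ \big|\ \varphi\in\V_k,\ \varphi(-S)=(-1)^k\varphi(S)\big\},
\end{equation}
where $-S$ is $S$ with the opposite orientation. Our main result is the following.

\begin{THM}[Theorem \ref{main}]\label{T1}
For $g\geq2$, there is an isomorphism of graded algebras
$$H^*(B\Diff_0(U_g);\Q)\simeq \R_g\otimes\Lambda(y_1,\ldots,y_g),\qquad |y_i|=3.$$
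The restriction to the circle associated with $S\in \Surf_g$ sends $y_i$ to $0$ and $\varphi\,u^k$ to $\varphi(S)u^k\in H^*(BS^1;\Q)$.
\end{THM}

In this respect $\Diff_0(U_g)$ resembles a compact Lie group of rank one, with a maximal torus for each marked surface.

\begin{COR}[Corollary \ref{nilpotent}]
A class in $H^*(B\Diff_0(U_g);\Q)$ vanishes on all these circles iff it is nilpotent, iff it belongs to the ideal $(y_1,\ldots,y_g)$.
\end{COR}

The element $p=u^2$ of $\R_g$ is a Pontryagin class. The Jacobi diagrams appear in the last degree in which $\R_g$ has generators over $\Q[p]$.

\begin{THM}[Theorem \ref{top}]\label{T3}
The $\Q[p]$-module $\R_g$ is free. Its space of generators in degree $2k$ is $\V_k/\V_{k-1}$, which is non-zero iff $0\leq k\leq 2g-2$. The space $\J_g$ is isomorphic to the subspace of $H_{4g-4}(B\Diff_0(U_g);\Q)$ annihilated by the ideal $(p,y_1,\ldots,y_g)$, and the pairing of a diagram $D$ with $\varphi\,u^{2g-2}$ is the value of $\varphi$ on the thickening of $D$.
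\end{THM}

We also describe $\pi_1\Diff_0(U_g)\otimes\Q$ (Corollary \ref{pi1}), and we interpret the weight systems which do not come from $\mathfrak{gl}_N$ as obstruction classes (Corollary \ref{glN}). The results concern the identity component and closed diagrams. We do not compute the cohomology of the whole group (see Remark \ref{whole}).

\vspace{.3cm}
By \cite{BBS}, $B\Diff_0(U_g)$ is a homotopy colimit of stabilizers of sphere systems, indexed by the spine of Outer space; the analogous description of handlebody groups is due to Giansiracusa \cite{G}. The homology of the stabilizers is built from the Poisson operad. The main step is to prove that the resulting coefficient systems have no higher homology (Theorem \ref{acyclic}). For this we filter the spine by the stars of roses, following Culler and Vogtmann \cite{CV}. Their pushing argument treats constant coefficients. We extend it to Poisson coefficients in Proposition \ref{local}, using a basis indexed by forests and an interpolation between families of cuts. The uncrossing inequalities which intervene are familiar in network design \cite{J}. For a single configuration space, the filtration $\V_*$ is that of Varchenko and Gelfand \cite{VG}, and its relation with equivariant cohomology is due to Moseley \cite{M}.

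\vspace{.3cm}
\noindent\textbf{Notation.} Throughout the paper:
\begin{itemize}
\item $g\geq2$ is fixed, $U=U_g$ and $F_g=\langle x_1,\ldots,x_g\rangle$;
\item vector spaces, homology and cohomology are over $\Q$, and $(-)^{\#}$ is the linear dual;
\item $Z\hq G$ is the homotopy quotient of a $G$-space $Z$;
\item $H^*(B\SO(2))=\Q[u]$ and $H^*(B\SO(3))=\Q[p]$, with $p=u^2$.
\end{itemize}

\section{Marked graphs, Jacobi diagrams and surfaces}

\subsection{Generalities on marked graphs}\label{graphs}
Graphs are finite and connected, with all vertices of valence at least $3$. Loops and separating edges are allowed. A \textit{marking} of $\Gamma$ is an outer isomorphism $F_g\simeq\pi_1(\Gamma)$. The isomorphism classes of marked graphs form a poset $K$, with an arrow $\Gamma'\to\Gamma$ when $\Gamma$ is obtained from $\Gamma'$ by collapsing a forest. A marked graph has no non-trivial automorphism, and $K$ is contractible \cite{CV}.

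A \textit{coefficient system} is a functor $L$ from $K$ to vector spaces. Its homology $H_*(K;L)$ is that of the complex
$$C_i(K;L)=\bigoplus_{\Gamma_0\to\cdots\to\Gamma_i}L(\Gamma_0),$$
where the sum is over strict chains. In particular $H_0(K;L)=\mathrm{colim}\,L$.

Let $X$ be a finite set with at least three elements. A \textit{split} of $X$ is a partition into two \textit{sides}, each having at least two elements. Two splits are \textit{compatible} if a side of one is disjoint from a side of the other; otherwise they \textit{cross}. A \textit{tree on $X$} is a set $\tau$ of pairwise compatible splits. It is the set of internal edges of a unique tree with leaves $X$ and without bivalent vertex.

A \textit{rose} is a marked graph $\rho$ with one vertex, and its edges are called \textit{petals}. Let $X$ be the set of its $2g$ half-edges. The marked graphs collapsing to $\rho$ are the graphs $\rho_\tau$ obtained by replacing the vertex by a tree $\tau$ on $X$, and $\rho_{\tau'}\to\rho_\tau$ iff $\tau'\supset\tau$.

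A \textit{system on $X$} is a functor $L$ on trees, with maps $L(\tau')\to L(\tau)$ for $\tau'\supset\tau$. For an ordered set $R$ of splits, we consider the complex
$$\Ch(R;L)=\bigoplus_{\sigma\subset R}L(\sigma).$$
The sum is over the trees $\sigma$ contained in $R$, including the empty one. The summand $L(\sigma)$ has degree $|\sigma|$, and the differential is the alternating sum of the maps which remove one split. We say that $L$ is \textit{$R$-acyclic} if this complex has no homology in positive degree. This property is stable under extensions of systems.

\subsection{Marked Jacobi diagrams and marked surfaces}
Let $\Rib(\Gamma)$ be the set of choices of a cyclic order of the half-edges at each vertex of $\Gamma$. A collapse $\Gamma'\to\Gamma$ induces a map $\Rib(\Gamma')\to\Rib(\Gamma)$, and we set
$$\Surf_g=\underset{\Gamma\in K}{\mathrm{colim}}\ \Rib(\Gamma).$$
Thickening ribbon graphs identifies $\Surf_g$ with the set of marked oriented surfaces of the introduction \cite{Har}. Reversing all the cyclic orders gives the involution $S\mapsto -S$.

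A \textit{marked Jacobi diagram} $D$ is a trivalent marked graph $\Gamma$ with an element of $\Rib(\Gamma)$. The space $\J_g$ is spanned by these diagrams, modulo AS and IHX. For $\varepsilon\in\{\pm1\}^{2g-2}$, let $D_\varepsilon$ be obtained from $D$ by reversing the cyclic order at the vertices $v$ such that $\varepsilon_v=-1$. A function on $\Rib(\Gamma)$ is then a polynomial in the $\varepsilon_v$ which is affine in each variable, and its degree does not depend on $D$. This defines the filtration $\V_*$ and the algebra $\R_g$ of (\ref{Rees}). The value of $\varphi:\Surf_g\to\Q$ on the thickening of $D$ is
\begin{equation}\label{thick}
\langle\varphi,D\rangle=\sum_{\varepsilon}\Big(\prod_v\varepsilon_v\Big)\varphi(D_\varepsilon).
\end{equation}

\section{On the Poisson operad and cut families}\label{Poisson}

This section is purely combinatorial. Only Proposition \ref{local} is used in the sequel.

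\subsection{Statement of the result}
For a finite set $Y$, let $P(Y)$ be the multilinear part of the free Poisson algebra on $Y$. It has dimension $|Y|!$ and it is graded by the number of brackets.

Choose a \textit{root} $x_0\in X$ and let $Y=X\setminus\{x_0\}$. We identify a split with its side contained in $Y$. The vertices $v$ of a tree $\tau$ then correspond to the sets $\alpha\in\tau\cup\{Y\}$. The set $\inp(v)$ of \textit{inputs} of $v$ consists of the maximal proper subsets of $\alpha$ which are singletons or belong to $\tau$. The operadic composition makes
$$P(\tau)=\bigotimes_v P(\inp(v))$$
a system on $X$. We denote by $P_k$ its summand with $k$ brackets. Since the Poisson operad is cyclic \cite{GK}, these systems do not depend on the root, up to isomorphism.

Given weights $w_{ij}=w_{ji}\geq0$, for $i\neq j$ in $X$, we define the \textit{cut function}
$$f(A)=\sum_{i\in A,\ j\notin A}w_{ij},$$
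and we write $f(i)$ for $f(\{i\})$. Counting the contribution of each pair gives
\begin{equation}\label{submod}
f(A\cap B)+f(A\cup B)\leq f(A)+f(B),\qquad f(A\setminus B)+f(B\setminus A)\leq f(A)+f(B).
\end{equation}
Given also real \textit{thresholds} $c_{ij}=c_{ji}\leq\min(f(i),f(j))$, the associated \textit{cut family} is the set of splits $\{A,X\setminus A\}$ such that $f(A)<c_{ij}$ for some $i\in A$ and $j\notin A$.

\begin{prop}\label{local}
For every cut family $R$, the system $P$ is $R$-acyclic. Hence so are the systems $P_k$.
\end{prop}

We first treat the largest possible thresholds, by reducing to constant coefficients. The general case is deduced in Section \ref{interpolation}.

\subsection{A basis indexed by forests}
Fix a total order on $Y$. We call its large elements \textit{heavy}, and we denote by $h(\alpha)$ the heaviest element of a non-empty subset $\alpha$. A \textit{forest} is a map $\pi:Y\to Y\sqcup\{\emptyset\}$ such that $\pi(i)$ is either $\emptyset$ or heavier than $i$. We regard $\emptyset$ as larger than all the elements of $Y$, and we order forests by comparing their values at the lightest element where they differ.

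Suppose that $|Y|\geq2$. Let $m$ be the lightest element and $Y'=Y\setminus\{m\}$. For $x\in P(Y')$, let $D_\emptyset(x)=m\cdot x$ and, for $j\in Y'$, let $D_j(x)$ be obtained from $x$ by substituting $[j,m]$ for $j$. Since $[-,m]$ is a derivation, the images of these $|Y|$ operators span $P(Y)$. Comparing dimensions gives
$$P(Y)=\bigoplus_{j\in Y'\sqcup\{\emptyset\}}D_j(P(Y')).$$
The formula $e_\pi=D_{\pi(m)}(e_{\pi|Y'})$ therefore defines inductively a basis of $P(Y)$ indexed by the forests.

A non-empty subset $\alpha\subset Y$, with $a=h(\alpha)$, is \textit{$\pi$-admissible} if:
\begin{enumerate}
\item[(i)] $\pi(i)\in\alpha\sqcup\{\emptyset\}$ for all $i\in\alpha\setminus\{a\}$;
\item[(ii)] $\pi(i)\notin\alpha\setminus\{a\}$ for all $i\notin\alpha$.
\end{enumerate}

\begin{lem}\label{basis}
For a tree $\tau$, the map $P(\tau)\to P(Y)$ is injective. Its image has a basis of elements of the form $e_\pi+(\text{smaller terms})$, one for each forest $\pi$ such that all the members of $\tau$ are $\pi$-admissible.
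\end{lem}

\begin{proof}
Order the inputs of each vertex by their heaviest elements. Then $P(\tau)$ has a basis indexed by the families $(\pi_v)$, where $\pi_v$ is a forest on $\inp(v)$. We associate a forest $\pi$ with such a family. Put $\pi(h(Y))=\emptyset$. For $i\neq h(Y)$, let $\beta$ be the largest set, among the singletons and the members of $\tau$, such that $h(\beta)=i$. It is an input of a vertex $v$, and not the heaviest one. Put $\pi(i)=h(\pi_v(\beta))$, where $h(\emptyset)=\emptyset$.

Condition (i) for the members of $\tau$ says that $\pi(i)$ is $\emptyset$ or lies in an input of $v$. Condition (ii) says that, in the latter case, it is the heaviest element of this input. So $(\pi_v)\mapsto\pi$ is a bijection onto the set of forests in the statement.

We show by induction on $|Y|$ that the composite $x$ of the $e_{\pi_v}$ has leading term $e_\pi$. The singleton $\{m\}$ is the lightest input of a vertex $v$. Remove it, and erase $v$ if only one input remains. The composite $x'\in P(Y')$ of the restricted family has leading term $e_{\pi|Y'}$.

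If $\pi_v(\{m\})=\beta\neq\emptyset$, then $x=\sum_{j\in\beta}D_j(x')$, because $[-,m]$ is a derivation. Its leading term is $D_{h(\beta)}(e_{\pi|Y'})=e_\pi$.

If $\pi_v(\{m\})=\emptyset$, substituting the unit for $m$ turns $x$ into $x'$. This substitution is left inverse to $D_\emptyset$ and kills the image of $D_j$ for $j\in Y'$. So $x=D_\emptyset(x')+\sum_{j\in Y'}D_j(x_j)$ for some $x_j$, and the leading term is again $e_\pi$.
\end{proof}

\begin{lem}\label{uncross}
Let $\alpha,\beta$ be $\pi$-admissible subsets such that $\alpha\cap\beta$, $\alpha\setminus\beta$ and $\beta\setminus\alpha$ are non-empty. Then one of the pairs $\{\alpha\cup\beta,\alpha\cap\beta\}$ and $\{\alpha\setminus\beta,\beta\setminus\alpha\}$ consists of $\pi$-admissible sets whose heaviest elements are $h(\alpha)$ and $h(\beta)$.
\end{lem}

\begin{proof}
Let $a=h(\alpha)$ and $b=h(\beta)$. We may assume that $a\geq b$.

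Suppose that $b\in\alpha$. Then $h(\alpha\cup\beta)=a$ and $h(\alpha\cap\beta)=b$, and we have
$$(\alpha\cup\beta)\setminus\{a\}=(\alpha\setminus\{a\})\cup(\beta\setminus\{b\}),\qquad (\alpha\cap\beta)\setminus\{b\}=(\alpha\setminus\{a\})\cap(\beta\setminus\{b\}).$$
Conditions (i) and (ii) for $\alpha\cup\beta$ and $\alpha\cap\beta$ follow from these equalities.

Suppose that $b\notin\alpha$. Then $a>b$, so $\alpha\cap\beta$ contains neither $a$ nor $b$, and the two differences have heaviest elements $a$ and $b$. Let $i\in\alpha\setminus\beta$ with $i\neq a$. Then $\pi(i)\in\alpha\sqcup\{\emptyset\}$, and $\pi(i)\notin\alpha\cap\beta$ by (ii) for $\beta$. This proves (i) for $\alpha\setminus\beta$. Now let $\pi(i)\in\alpha\setminus\beta$ with $\pi(i)\neq a$. Then $i\in\alpha$ by (ii) for $\alpha$, and $i\notin\alpha\cap\beta$ by (i) for $\beta$. This proves (ii). The same argument applies to $\beta\setminus\alpha$.
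\end{proof}

\subsection{The maximal cut family}
Let $\overline{R}$ be the cut family with thresholds $\overline{c}_{ij}=\min(f(i),f(j))$.

\begin{lem}\label{maximal}
If the numbers $f(i)$ are distinct, then $P$ is $\overline{R}$-acyclic.
\end{lem}

\begin{proof}
Order $X$ by the values $f(i)$, and take the heaviest element as root. For $\emptyset\neq\alpha\subset Y$, let
$$d(\alpha)=f(h(\alpha))-f(\alpha).$$
We have $d=0$ on singletons and $d(Y)<0$. So $\overline{R}$ is exactly the set of the $\alpha$ such that $d(\alpha)>0$.

Filter $P(Y)$ by the order on the basis $(e_\pi)$. By Lemma \ref{basis}, this induces a finite filtration of $\Ch(\overline{R};P)$. The quotient indexed by $\pi$ is the augmented chain complex, with the empty simplex in degree $0$, of a simplicial complex $\Delta_\pi$. The vertices of $\Delta_\pi$ are the $\pi$-admissible members of $\overline{R}$, and its simplices are the sets of pairwise compatible vertices. It suffices to prove that $\Delta_\pi$ is empty or contractible.

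Let $\mu$ be a vertex on which $d$ is maximal, and let $\alpha$ be a vertex crossing $\mu$. By Lemma \ref{uncross} and (\ref{submod}), there are two admissible sets $\alpha',\alpha''$ such that
$$d(\alpha')+d(\alpha'')\geq d(\alpha)+d(\mu).$$
By the maximality of $d(\mu)$, both terms on the left are at least $d(\alpha)>0$. So $\alpha'$ and $\alpha''$ are vertices. In both cases of Lemma \ref{uncross}, we obtain the following property:
\begin{itemize}
\item[$(*)$] each side $A\subset X$ of $\alpha$ contains a side $A'$ of a vertex, where $A'$ is the intersection of $A$ with a side of $\mu$.
\end{itemize}
The vertex given by $A'$ is compatible with $\alpha$ and with $\mu$.

We now delete the vertices crossing $\mu$, one at a time. Among the sides of the remaining ones, choose a side $A$, of a vertex $\alpha$, which is minimal for inclusion. Let $A'$ be given by $(*)$. Let $\beta\neq\alpha$ be a remaining vertex compatible with $\alpha$. It has a side $B$ contained in $A$ or in $X\setminus A$. In the second case, $B\cap A'=\emptyset$. In the first case, $\beta$ does not cross $\mu$, by the minimality of $A$. Since $X\setminus B$ meets both sides of $\mu$, the set $B$ lies in one of them. So $B\subset A'$ or $B\cap A'=\emptyset$.

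Thus the link of $\alpha$ is a cone, whose apex is the vertex given by $A'$, and deleting $\alpha$ does not change the homotopy type. At the end of the process we obtain a cone with apex $\mu$.
\end{proof}

\subsection{The general case}\label{interpolation}

\begin{proof}[Proof of Proposition \ref{local}]
We argue by induction on $|X|$. For $|X|=3$ there is no split. Decrease the thresholds slightly, and then perturb the weights. Without changing $R$, we may thus assume that $f$ takes distinct values on distinct partitions of $X$ into two non-empty sets.

For $t\in\mathbb{R}$, the thresholds $c^t_{ij}=\max(c_{ij},\min(t,\overline{c}_{ij}))$ define the cut family
$$R_t=R\cup\{\alpha\in\overline{R}\mid f(\alpha)<t\}.$$
As $t$ increases, $R_t$ passes from $R$ to $\overline{R}$ by the addition of one split at a time. By Lemma \ref{maximal}, it suffices to prove the following: if $\alpha=\{A_1,A_2\}\notin R_t$ and $P$ is $(R_t\cup\{\alpha\})$-acyclic, then $P$ is $R_t$-acyclic.

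The splits compatible with $\alpha$ and distinct from it are the splits of $X_1=A_1\sqcup\{*\}$ and of $X_2=A_2\sqcup\{*\}$. Let $R^1$ and $R^2$ be the sets of those which belong to $R_t$. On $X_1$, keep the weights and the thresholds $c^t_{ij}$ inside $A_1$, and put
$$w_{i*}=\sum_{j\in A_2}w_{ij},\qquad c_{i*}=\max_{j\in A_2}c^t_{ij}.$$
We have $c_{i*}\leq f(i)$. We also have $c_{i*}\leq f(A_1)=f(*)$, because $\alpha\notin R_t$. So $R^1$ is a cut family on the smaller set $X_1$, and the same holds for $R^2$. There is an exact sequence of complexes
$$0\to\Ch(R_t;P)\to\Ch(R_t\cup\{\alpha\};P)\to\big(\Ch(R^1;P)\otimes\Ch(R^2;P)\big)[1]\to0.$$
By induction, the homology of the last term is concentrated in degree $1$. Hence, for $i\geq1$, the $i$-th homology group of the first term injects into that of the second, which is zero.
\end{proof}

\section{Coefficient systems on the spine of Outer space}

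We say that a coefficient system $L$ is \textit{of Poisson type} if, for every rose $\rho$, the system $\tau\mapsto L(\rho_\tau)$ has a finite filtration whose quotients are isomorphic to systems $P_k$.

\begin{thm}\label{acyclic}
If $L$ is of Poisson type, then $H_i(K;L)=0$ for $i>0$. Moreover, there is a rose $\rho$, independent of $L$, such that $L(\rho)\to\mathrm{colim}\,L$ is injective.
\end{thm}

The proof uses the following weights on edges. For a non-trivial conjugacy class $\gamma$ of $F_g$ and an edge $e$ of a marked graph, let $n(\gamma,e)$ be the number of times that the reduced loop representing $\gamma$ crosses $e$. This number is unchanged by the collapse of a forest not containing $e$.

\begin{lem}\label{weights}
There are real numbers $t_\gamma>0$ such that the sums $f(e)=\sum_\gamma t_\gamma\, n(\gamma,e)$ are finite and satisfy:
\begin{enumerate}
\item two distinct edges of a marked graph, which are not both loops, have distinct weights $f$;
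\item for every $C$, only finitely many roses have norm $\|\rho\|:=\sum_{e}f(e)\leq C$.
\end{enumerate}
\end{lem}

\begin{proof}
Enumerate the classes as $\gamma_1,\gamma_2,\ldots$, and let $|\gamma|$ be the cyclic word length. Choose the $t_{\gamma_j}$ independently and uniformly in the intervals $(0,2^{-j}/|\gamma_j|)$. The length of $\gamma$ in a given marked graph is at most a constant times $|\gamma|$, so the sums converge.

Let $e\neq e'$ be edges of $\Gamma$, where $e$ is not a loop. All the vertices of $\Gamma\setminus e$ have valence at least $2$, so $e'$ lies on a reduced loop avoiding $e$. Hence $f(e)\neq f(e')$ almost surely. There are countably many such conditions, which gives (1).

If $\|\rho\|\leq C$, the translation lengths of the elements $x_i$ and $x_ix_j$ in the universal cover of $\rho$ are bounded in terms of $C$. The distance between the axes of $x_i$ and $x_j$ is at most half the translation length of $x_ix_j$. Finitely many subtrees which meet pairwise have a common point, so some vertex is at bounded distance from all these axes. This vertex is moved a bounded distance by each $x_i$. The marking is therefore given by words of bounded length, which proves (2).
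\end{proof}

\begin{proof}[Proof of Theorem \ref{acyclic}]
List the roses as $\rho^1,\rho^2,\ldots$ by non-decreasing norm. Let $K_j$ be the poset of marked graphs collapsing to one of $\rho^1,\ldots,\rho^j$. Fix $j$, and let $\rho=\rho^j$, with set of half-edges $X$.

For $a\neq b$ in $X$, let $w_{ab}$ be the sum over $\gamma$ of $t_\gamma$ times the number of passages of $\gamma$ through the vertex using the pair $\{a,b\}$. The associated cut function takes the value $f(e)$ on both half-edges $e^+,e^-$ of a petal $e$. Its value on a split $\alpha$ is the weight of the corresponding edge of $\rho_\tau$, for any $\tau$ containing $\alpha$. Take the threshold $f(e)$ for each pair $\{e^+,e^-\}$, and $0$ for the other pairs. This defines the cut family
$$R=\{\alpha\mid \alpha\text{ separates }e^+\text{ from }e^-\text{ and }f(\alpha)<f(e),\text{ for some petal }e\}.$$

By Lemma \ref{weights}(1), every marked graph has a unique spanning tree of maximal weight, hence a unique rose of minimal norm among its collapses. A spanning tree has maximal weight iff no edge outside it is heavier than an edge of its fundamental cycle. So $K_j\setminus K_{j-1}$ consists of the graphs $\rho_\tau$ such that $\tau\cap R=\emptyset$. It follows that the complex
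$$Q=C_*(K_j;L)/C_*(K_{j-1};L)$$
is the sum of the $L(\rho_{\tau_0})$ over the strict chains $\tau_0\supset\cdots\supset\tau_i$ such that $\tau_i\cap R=\emptyset$.

For a tree $\sigma\subset R$, let $\T_\sigma$ be the poset of trees containing $\sigma$. Consider the double complex $\bigoplus_{\sigma\subset R}C_*(\T_\sigma;L)$, whose second differential removes splits from $\sigma$. For a fixed chain $\tau_0\supset\cdots\supset\tau_i$, this differential is that of the augmented chain complex of the simplex with vertex set $\tau_i\cap R$. So the total complex is quasi-isomorphic to $Q$. On the other hand, $\sigma$ is a terminal object of $\T_\sigma$, so the total complex is also quasi-isomorphic to $\Ch(R;L)$.

By Proposition \ref{local}, $Q$ has no homology in positive degree. By induction, $H_i(K_j;L)=0$ for $i>0$, and the maps $H_0(K_{j-1};L)\to H_0(K_j;L)$ are injective. We conclude by passing to the colimit over $j$, since $H_0(K_1;L)=L(\rho^1)$.
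\end{proof}

\section{The cohomology of $B\Diff_0(U_g)$}

\subsection{Generalities on sphere systems}\label{spheres}
A \textit{simple sphere system} in $U$ is a disjoint union of embedded $2$-spheres whose complementary components are simply connected, such that no sphere bounds a ball and no two spheres are parallel. Its dual graph is a marked graph. We use the following results.
\begin{enumerate}
\item[(A)] The inclusion $\SO(3)\to\Diff^+(S^2)$ is a homotopy equivalence, and $\Diff(D^3\ \mathrm{rel}\ \partial)$ is contractible \cite{S,H83}.
\item[(B)] The map $\pi_0\Diff^+(U)\to\Out(F_g)$ is onto, with finite kernel \cite{L}. The dual graph identifies the poset of isotopy classes of simple sphere systems with $K$ \cite{H95}.
\item[(C)] Let $\mathrm{Sep}_i$ be the space of strictly decreasing chains $\Sigma_0\supset\cdots\supset\Sigma_i$ of simple sphere systems, with the $C^\infty$ topology. The realization of the semi-simplicial space $\mathrm{Sep}_\bullet$ is weakly contractible \cite[Section 3]{BBS}.
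\end{enumerate}
In the terminology of \cite{BBS}, the simple sphere systems of $U$ are the separating systems without parallel spheres.

Let $\Sigma$ be a system with dual graph $\Gamma$. Let $\D_\Gamma\subset\Diff^+(U)$ be the subgroup preserving each sphere of $\Sigma$ and its coorientation, and let $\D^0_\Gamma=\D_\Gamma\cap\Diff_0(U)$. The group $\D_\Gamma$ acts trivially on $\Gamma$, so $\D^0_\Gamma$ has finite index in it, by (B). Since $\Gamma$ has no automorphism, $\D^0_\Gamma$ is the stabilizer of $\Sigma$ in $\Diff_0(U)$.

By isotopy extension and (B), $\mathrm{Sep}_i$ is a disjoint union of $\Diff_0(U)$-orbits, one for each strict chain $\Gamma_0\to\cdots\to\Gamma_i$ in $K$, with stabilizer $\D^0_{\Gamma_0}$. Taking homotopy quotients in (C), we obtain a spectral sequence
\begin{equation}\label{ss}
E^2_{i,q}=H_i\big(K;\ \Gamma\mapsto H_q(B\D^0_\Gamma)\big)\ \Longrightarrow\ H_{i+q}(B\Diff_0(U)).
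\end{equation}

\subsection{On the stabilizers}
Let $\rho$ be a rose with set of half-edges $X=Y\sqcup\{x_0\}$. For a tree $\tau$ on $X$, let $E(\tau)$ be the space of configurations of round balls in the interior of $D^3$, indexed by the singletons of $Y$ and the members of $\tau$, which are disjoint or strictly nested according to $\tau$. It is the product, over the vertices $v$, of the spaces of little $3$-discs indexed by $\inp(v)$. Forgetting balls corresponds to the operadic composition.

By \cite{C}, $H_*(E(\tau))=P(\tau)$ as systems on $X$, with the bracket in degree $2$. Moreover $E(\tau)$ is simply connected and its cohomology is generated in degree $2$. Let
$$A(\tau)=H^*(E(\tau)\hq\SO(3)).$$
Since the Serre spectral sequence is concentrated in even degrees, $A(\tau)$ is a free $\Q[p]$-module and
\begin{equation}\label{modp}
A(\tau)/pA(\tau)=P(\tau)^{\#},
\end{equation}
naturally in $\tau$.

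\begin{lem}\label{stab}
For $\Gamma=\rho_\tau$, there are isomorphisms of algebras, natural in $\tau$,
$$H^*(B\D^0_\Gamma)\simeq H^*(B\D_\Gamma)\simeq A(\tau)\otimes\Lambda(y_e\mid e\text{ a petal of }\rho),\qquad |y_e|=3.$$
\end{lem}

\begin{proof}
Cutting $U$ along the spheres dual to the petals gives a $3$-sphere with holes indexed by $X$. We view it as $D^3$ with holes indexed by $Y$. Let $G(\tau)$ be the group of its orientation-preserving diffeomorphisms which preserve each boundary sphere and each sphere of $\tau$.

By (A), $G(\tau)$ is equivalent to the stabilizer in $\Diff^+(D^3)\simeq\SO(3)$ of a nested configuration of smooth balls. The group $\Diff^+(D^3)$ acts transitively on the space of these configurations. By (A) again, this space is weakly equivalent to its subspace $E(\tau)$. Thus
$$BG(\tau)\simeq E(\tau)\hq\SO(3),$$
compatibly with forgetting spheres. All the spheres of a round configuration are identified $\SO(3)$-equivariantly by translations and dilations. So each boundary sphere defines an $S^2$-bundle over $BG(\tau)$ with Pontryagin class $p$.

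Up to the contractible choice of collars, $\D_\Gamma$ is the subgroup of $G(\tau)$ whose restrictions to the spheres $e^+$ and $e^-$ agree, for each petal $e$. The restriction $G(\tau)\to\Diff^+(S^2)^X$ is a surjective fibration. Hence $B\D_\Gamma$ is the homotopy pullback of
$$BG(\tau)\longrightarrow (B\SO(3)\times B\SO(3))^g\longleftarrow B\SO(3)^g,$$
where the second map is a product of diagonals. We obtain a fibration
$$\SO(3)^g\to B\D_\Gamma\to BG(\tau),$$
which is pulled back from the case $\tau=\emptyset$. The generator of $H^3$ of the factor indexed by $e$ transgresses to the difference of the Pontryagin classes of $e^+$ and $e^-$, which is zero. So it extends to a class $y_e$, which is unique since $H^3(BG(\tau))=0$. The Leray--Hirsch theorem gives the second isomorphism.

Finally, $B\D^0_\Gamma\to B\D_\Gamma$ is a connected finite covering. As $BG(\tau)$ is simply connected, it restricts to a connected finite covering of the Lie group $\SO(3)^g$, which is a rational cohomology isomorphism. Comparing the Serre spectral sequences gives the first isomorphism.
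\end{proof}

The subalgebra $A(\tau)$ is generated by the classes of degrees $2$ and $4$ in $H^*(B\D^0_\Gamma)$. So it depends neither on $\rho$ nor on the root, and we denote it by $A(\Gamma)$. We obtain a decomposition, functorial on $K$,
\begin{equation}\label{decomposition}
H^*(B\D^0_\Gamma)=A(\Gamma)\otimes\Lambda\big(H^3(B\D^0_\Gamma)\big).
\end{equation}
The arrows of $K$ induce isomorphisms on the $g$-dimensional spaces $H^3(B\D^0_\Gamma)$.

\subsection{On the circle actions}
Let $r\in\Rib(\Gamma)$ and let $S$ be the associated surface. Each edge of $\Gamma$ has a dual arc $a\subset S$. The spheres $\partial(a\times D^2)$ form a simple sphere system in $\partial(S\times D^2)$, with dual graph $\Gamma$, and they are invariant under the rotations of $D^2$. Choose an orientation-preserving identification with $(U,\Sigma)$ inducing the identity of $\Gamma$. We obtain a homomorphism $S^1\to\D^0_\Gamma$, well defined up to conjugation in $\D_\Gamma$. By Lemma \ref{stab}, these conjugations act trivially on cohomology. So we have a map
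$$\res:H^*(B\D^0_\Gamma)\to\Q^{\Rib(\Gamma)}\otimes\Q[u],$$
which is natural with respect to collapses and kills the classes of odd degree.

\begin{lem}\label{circles}
The map $\res$ is injective on $A(\Gamma)$ and sends $p$ to $u^2$. The image of $A^{2k}(\Gamma)$ consists of the elements $\varphi\,u^k$ such that $\varphi(-r)=(-1)^k\varphi(r)$ and $\varphi$ has degree at most $k$ on $\Rib(\Gamma')$, for every trivalent $\Gamma'$ collapsing to $\Gamma$.
\end{lem}

\begin{proof}
Write $\Gamma=\rho_\tau$. The points of $E(\tau)$ fixed by $\SO(2)$ are the configurations centered on the axis. Their components are contractible and are indexed by the linear orders on the sets $\inp(v)$, that is, by $\Rib(\Gamma)$. Cutting $\partial(S\times D^2)$ along the spheres of the petals gives $S^3$ with a standard rotation, the holes being centered on the fixed circle in the cyclic order determined by $r$. Hence, on $A(\tau)$, the map $\res$ is the restriction to the fixed points.

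The algebra $A(\tau)$ is the algebra of invariants of the Weyl group in the free $\Q[u]$-module $H^*(E(\tau)\hq\SO(2))$. The Weyl group sends $u$ to $-u$ and $r$ to $-r$. By the localization theorem \cite{Hs}, $\res$ is injective on $A(\tau)$, its image satisfies the parity condition, and every $\varphi\,u^k$ satisfying this condition is in the image after multiplication by a power of $p$.

Suppose that $\Gamma$ is trivalent. Then $E(\tau)$ is equivariantly equivalent to $(S^2)^{2g-2}$, and
\begin{equation}\label{cube}
H^*(E(\tau)\hq\SO(2))=\Q[u,\omega_v]/(\omega_v^2-u^2),\qquad \res(\omega_v)=\varepsilon_v u,
\end{equation}
where $\omega_v$ is the equivariant Euler class of the sphere indexed by $v$. This proves the lemma in this case. By naturality, it also shows that the degree condition is necessary for every $\Gamma$.

Conversely, let $\varphi$ satisfy the two conditions. Write $p^j\varphi\,u^k=\res(a)$, with $j\geq0$ minimal. If $j>0$, then $a$ is not divisible by $p$, so it defines a non-zero linear form on $P(\tau)$, by (\ref{modp}). The Poisson operad is generated by binary operations. Hence, for some trivalent $\Gamma'\to\Gamma$, the restriction of $a$ to $A(\Gamma')$ is not divisible by $p$. By the trivalent case, this restriction is divisible by $p^j$, which is a contradiction.
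\end{proof}

\subsection{The cohomology ring}

\begin{thm}\label{main}
The space $H^3(B\Diff_0(U))$ has dimension $g$, and there is a canonical isomorphism of graded algebras
$$H^*(B\Diff_0(U))\simeq\R_g\otimes\Lambda\big(H^3(B\Diff_0(U))\big).$$
The restriction to the circle associated with $S\in\Surf_g$ kills $H^3$ and sends $\varphi\,u^k$ to $\varphi(S)u^k$.
\end{thm}

\begin{proof}
Filter $A(\tau)$ by the powers of $p$. By (\ref{modp}) and Lemma \ref{stab}, the coefficient systems $\Gamma\mapsto H_q(B\D^0_\Gamma)$ are of Poisson type. By Theorem \ref{acyclic}, the spectral sequence (\ref{ss}) is concentrated in the column $i=0$. Dualizing, the restriction maps give an isomorphism of graded algebras
$$H^*(B\Diff_0(U))\simeq\lim_{\Gamma\in K}H^*(B\D^0_\Gamma).$$
Since $K$ is contractible, the local system $H^3(B\D^0_\Gamma)$ is constant, of rank $g$. By (\ref{decomposition}), the limit is the tensor product of its exterior algebra with $\lim A(\Gamma)$.

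A compatible family of functions on the sets $\Rib(\Gamma)$ is the same as a function on $\Surf_g$. So Lemma \ref{circles} identifies $\lim A(\Gamma)$ with $\R_g$, and gives the formula for the restrictions to the circles.
\end{proof}

\begin{cor}\label{nilpotent}
The kernel of the restriction to the circles associated with the marked surfaces is the ideal generated by $H^3$. It is also the nilradical of $H^*(B\Diff_0(U))$.
\end{cor}

\begin{proof}
This ideal is nilpotent, and the quotient $\R_g$ embeds by restriction in the reduced ring $\prod_{S\in\Surf_g}\Q[u]$.
\end{proof}

\begin{cor}\label{pi1}
The space $\mathrm{Hom}(\pi_1\Diff_0(U),\Q)$ is isomorphic to the space of functions $\varphi\in\V_1$ such that $\varphi(-S)=-\varphi(S)$.
\end{cor}

\begin{proof}
The space $B\Diff_0(U)$ is simply connected, so this is $H^2(B\Diff_0(U))=\R_g^2$, by the Hurewicz theorem.
\end{proof}

\begin{rem}\label{whole}
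By Theorem \ref{main}, the finite kernel in (B) acts trivially on $H^*(B\Diff_0(U))$. So there is a spectral sequence converging to $H^*(B\Diff^+(U))$, whose second page is $H^*(\Out(F_g);\R_g\otimes\Lambda(H^3))$. We do not know whether it degenerates.
\end{rem}

\subsection{On weight systems}

\begin{thm}\label{top}
The $\Q[p]$-module $\R_g$ is free, and $(\R_g/p\R_g)^{2k}\simeq\V_k/\V_{k-1}$ is non-zero iff $0\leq k\leq 2g-2$. The pairing (\ref{thick}) induces an isomorphism
$$(\R_g/p\R_g)^{4g-4}\simeq\J_g^{\#}.$$
It identifies $\J_g$ with the subspace of $H_{4g-4}(B\Diff_0(U))$ annihilated by the ideal generated by $p$ and $H^3$.
\end{thm}

\begin{proof}
The graded module $\R_g$ is bounded below and has no $p$-torsion, so it is free. For $\varphi\in\V_k$, the function $S\mapsto\frac12(\varphi(S)+(-1)^k\varphi(-S))$ has the parity required in (\ref{Rees}) and is congruent to $\varphi$ modulo $\V_{k-1}$. A function of this parity which lies in $\V_{k-1}$ lies in $\V_{k-2}$. Hence $(\R_g/p\R_g)^{2k}\simeq\V_k/\V_{k-1}$, and this space vanishes for $k>2g-2$.

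Let $\overline{A}(\Gamma)=A(\Gamma)/pA(\Gamma)$. We have an exact sequence of coefficient systems of Poisson type
$$0\to(\overline{A}^{2k})^{\#}\to(A^{2k})^{\#}\to(A^{2k-4})^{\#}\to0.$$
By Theorem \ref{acyclic}, it remains exact after taking colimits. Therefore
\begin{equation}\label{limbar}
(\R_g/p\R_g)^{2k}=\lim\overline{A}^{2k}(\Gamma),
\end{equation}
and the colimit of $(\overline{A}^{2k})^{\#}$ is the subspace of $H_{2k}(B\Diff_0(U))$ annihilated by the ideal generated by $p$ and $H^3$. By the second part of Theorem \ref{acyclic}, this colimit contains $P_k(Y)$, where $|Y|=2g-1$. This space is non-zero for $0\leq k\leq2g-2$.

Now let $k=2g-2$ and $\Gamma=\rho_\tau$. The space $P_k(\tau)$ is the tensor product of the spaces of multilinear Lie words on the sets $\inp(v)$. It is thus spanned by the marked Jacobi diagrams $D$ collapsing to $\Gamma$, subject to AS and to IHX at the collapsed edges. Under the identification $P(\tau)=H_*(E(\tau))$, such a diagram corresponds to the fundamental class of a product of $2g-2$ spheres.

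In the notation of (\ref{cube}), the class $\prod_v\omega_v$ takes the value $2^{2g-2}$ on this fundamental class, and the multiples of $u$ vanish on it. So $\varphi\,u^{2g-2}$ takes the value $\langle\varphi,D\rangle$. This formula involves neither the rose nor the root. The identification of $(\overline{A}^{4g-4}(\Gamma))^{\#}$ with a space of diagrams is therefore functorial on $K$, and the colimit of these spaces is $\J_g$. We conclude by (\ref{limbar}).
\end{proof}

The elements of $(\J_g^{\#})^{\Out(F_g)}$ are the usual weight systems on closed connected Jacobi diagrams of loop degree $g$ without beads. Each of them is represented by a characteristic class, but this class cannot always be chosen invariant.

\begin{cor}\label{glN}
Such a weight system is represented by an $\Out(F_g)$-invariant class in $\R_g^{4g-4}$ iff it is a linear combination of $\mathfrak{gl}_N$ weight systems. The quotient of $(\J_g^{\#})^{\Out(F_g)}$ by these linear combinations embeds in $H^1(\Out(F_g);\R_g^{4g-8})$.
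\end{cor}

\begin{proof}
An invariant function on $\Surf_g$ depends only on the number $b(S)$ of boundary components. So it is a linear combination of the functions $N^{b(S)}$, for $N\geq1$. For $\varphi(S)=N^{b(S)}$, formula (\ref{thick}) is the $\mathfrak{gl}_N$ weight system \cite{BN}. The statement follows from the long exact cohomology sequence associated with
$$0\to\R_g^{4g-8}\xrightarrow{\ p\ }\R_g^{4g-4}\to\J_g^{\#}\to0.\qedhere$$
\end{proof}

\begin{thebibliography}{BBS2}

\bibitem[BN]{BN} D. Bar-Natan, \textit{On the Vassiliev knot invariants}, Topology 34 (1995).

\bibitem[BBS]{BBS} R. Boyd, C. Bregman and J. Steinebrunner, \textit{Moduli spaces of 3-manifolds with boundary are finite}, arXiv:2404.12748.

\bibitem[BBS2]{BBS2} R. Boyd, C. Bregman and J. Steinebrunner, \textit{The prime decomposition fibre sequence for moduli spaces of reducible 3-manifolds}, preprint.

\bibitem[CR]{CR} E. C\'esar de S\'a and C. Rourke, \textit{The homotopy type of homeomorphisms of 3-manifolds}, Bull. Amer. Math. Soc. (N.S.) 1 (1979).

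\bibitem[C]{C} F. Cohen, \textit{The homology of $\mathcal{C}_{n+1}$-spaces, $n\geq0$}, in The homology of iterated loop spaces, Lecture Notes in Math. 533, Springer, 1976.

\bibitem[CV]{CV} M. Culler and K. Vogtmann, \textit{Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986).

\bibitem[GK]{GK} E. Getzler and M. Kapranov, \textit{Cyclic operads and cyclic homology}, in Geometry, topology, and physics, International Press, 1995.

\bibitem[G]{G} J. Giansiracusa, \textit{The framed little 2-discs operad and diffeomorphisms of handlebodies}, J. Topol. 4 (2011).

\bibitem[HM]{HM} K. Habiro and G. Massuyeau, \textit{The Kontsevich integral for bottom tangles in handlebodies}, Quantum Topol. 12 (2021).

\bibitem[Har]{Har} J. Harer, \textit{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem[H81]{H81} A. Hatcher, \textit{On the diffeomorphism group of $S^1\times S^2$}, Proc. Amer. Math. Soc. 83 (1981).

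\bibitem[H83]{H83} A. Hatcher, \textit{A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983).

\bibitem[H95]{H95} A. Hatcher, \textit{Homological stability for automorphism groups of free groups}, Comment. Math. Helv. 70 (1995).

\bibitem[HL]{HL} H. Hendriks and F. Laudenbach, \textit{Diff\'eomorphismes des sommes connexes en dimension trois}, Topology 23 (1984).

\bibitem[Hs]{Hs} W.-Y. Hsiang, \textit{Cohomology theory of topological transformation groups}, Springer, 1975.

\bibitem[J]{J} K. Jain, \textit{A factor 2 approximation algorithm for the generalized Steiner network problem}, Combinatorica 21 (2001).

\bibitem[KM]{KM} J. Kalliongis and D. McCullough, \textit{Isotopies of 3-manifolds}, Topology Appl. 71 (1996).

\bibitem[L]{L} F. Laudenbach, \textit{Sur les 2-sph\`eres d'une vari\'et\'e de dimension 3}, Ann. of Math. 97 (1973).

\bibitem[M]{M} D. Moseley, \textit{Equivariant cohomology and the Varchenko--Gelfand filtration}, J. Algebra 472 (2017).

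\bibitem[S]{S} S. Smale, \textit{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959).

\bibitem[TW]{TW} V. Turchin and T. Willwacher, \textit{Commutative hairy graphs and representations of $Out(F_r)$}, J. Topol. 10 (2017).

\bibitem[VG]{VG} A. Varchenko and I. Gelfand, \textit{Heaviside functions of a configuration of hyperplanes}, Funct. Anal. Appl. 21 (1987).

\bibitem[V]{V} C. Vespa, \textit{On the functors associated with beaded open Jacobi diagrams}, arXiv preprint, 2022.

\end{thebibliography}

\end{document}
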